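\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,parskip,geometry}
\newtheorem{theorem}{THEOREM}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pb}{\mathbf{P}_\beta}
\newcommand{\Eb}{\mathbf{E}_\beta}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\begin{document}
\title{\textbf{Critical random forests above and below\\ the upper critical dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider long-range percolation on $\Z^d$, with edge weights of order $\beta|x-y|^{-d-\alpha}$ for some $0<\alpha<d$, conditioned to have no cycles. We show that this random forest has a continuous phase transition, and we study its critical trees. When $d>3\alpha$, the size of the tree containing the origin has the mean-field tail $n^{-1/2}$. When $d<3\alpha$ and $d\le2$, the tail has order $n^{-(d-\alpha)/(d+\alpha)}$ instead, and the largest tree in a box of side $r$ has order $r^{(d+\alpha)/2}$. No small parameter is needed. The main step is to show that, as long edges are added, the magnetisation follows Burgers' equation up to an explicit error which does not depend on the edges already present.
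\end{abstract}

\section{Introduction}

Let $V$ be a finite set, and give each pair $\{x,y\}\subseteq V$ a weight $W_{xy}\ge0$. The \emph{arboreal gas} is the random forest on $V$ which equals $F$ with probability proportional to $W^F:=\prod_{xy\in F}W_{xy}$. Equivalently, it is bond percolation with edge probabilities $W_{xy}/(1+W_{xy})$, conditioned to have no cycles. Equal weights give $F(N,p)$, the conditioned version of the Erd\H{o}s--R\'enyi graph $G(N,p)$. The phase transition for forests on the complete graph was found by {\L}uczak and Pittel \cite{LP}, and the critical window was described by Martin and Yeo \cite{MY}:

\begin{prop}\label{MYprop}
Let $p=N^{-1}+\lambda N^{-4/3}$, where $\lambda\in\mathbb{R}$, and let $C_1\ge C_2\ge\dots$ be the tree sizes of $F(N,p)$. Then $N^{-2/3}(C_1,C_2,\dots)$ converges in distribution, in $\ell^2$, to the ordered excursion lengths of a reflected diffusion.
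\end{prop}

The limit differs from the one obtained by Aldous \cite{Aldous} for $G(N,p)$, but the exponent $2/3$ is the same.

Much of the later work asks what becomes of this picture in finite dimension. For nearest-neighbour weights $\beta$, Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} showed that there is no percolation on $\Z^2$, and Bauerschmidt, Crawford and Helmuth \cite{BCH} showed that there is percolation on $\Z^d$ for $d\ge3$ and large $\beta$. Halberstam and Hutchcroft \cite{HH} proved that the infinite tree is unique for $d\le4$. At the critical point, Deng, Garoni and Sokal \cite{DGS} estimated the exponents numerically for $d=3,4,5$, and the upper critical dimension is expected to be six. We know of no earlier proof of a non-mean-field critical exponent for the model.

In this paper we treat weights on $\Z^d$ which decay like $|x-y|^{-d-\alpha}$. For such weights the role of dimension six is played by $d=3\alpha$. We find the order of the critical tree-size distribution whenever $d>3\alpha$, and also throughout the range $\alpha<d<3\alpha$ in dimensions one and two, where the answer is not the mean-field one.

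The usual tools of percolation theory are missing here. The Harris inequality fails, and connection probabilities are not known to increase with the weights. We work instead with the \emph{magnetisation}, which is introduced in Section \ref{sec:mag}, after the statements of the results.

\subsection{Definition of the model}

Write $|x|$ for the sup norm on $\Z^d$, and $B_r:=\{x:|x|\le r\}$. A \emph{kernel} is a summable function $W:\Z^d\to[0,\infty)$ with $W(0)=0$ and $W(-x)=W(x)$. Let $\T_L$ be $B_L$ with addition modulo $2L+1$, and let $N:=|\T_L|$. A kernel gives weights $W_{xy}=W(x-y)$ on $\T_L$, where the difference is taken in $\T_L$.

Throughout, we fix $d\ge1$, $\alpha\in(0,d)$, and a kernel $J$ such that $|x|^{d+\alpha}J(x)$ is bounded away from $0$ and $\infty$ on $x\neq0$. Positive constants $c$ and $C$, and those implicit in $\asymp$, depend only on $d$, $\alpha$ and $J$.

For $\beta>0$, let $\Pb$ be any subsequential weak limit, as $L\to\infty$, of the arboreal gas on $\T_L$ with kernel $\beta J$. This is the law of a translation-invariant random forest on $\Z^d$. We write $T_x$ for the vertex set of the tree containing $x$, and $x\con y$ if $y\in T_x$.

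\begin{definition}\label{phases}
We call $\beta$ \emph{subcritical} if $\Eb|T_0|<\infty$, \emph{supercritical} if $\Pb(|T_0|=\infty)>0$, and \emph{critical} otherwise.
\end{definition}

\subsection{Main results}

The first theorem says that there is a phase transition, and that it is continuous.

\begin{theorem}\label{phasethm}
Definition \ref{phases} does not depend on the choice of subsequential limit. The subcritical values form an open set containing all small $\beta$, and the supercritical values form an open set containing all large $\beta$. In particular, $\beta_c:=\inf\{\beta\text{ supercritical}\}$ is critical, and all trees are finite at $\beta_c$.
\end{theorem}

The next two give the critical exponents.

\begin{theorem}\label{tailthm}
Let $\beta$ be critical, and let $n\ge2$.
\begin{itemize}
\item[(i)] If $d>3\alpha$, then $\Pb(|T_0|\ge n)\asymp n^{-1/2}$.
\item[(ii)] If $d=3\alpha$, then $cn^{-1/2}(\log n)^{-1}\le\Pb(|T_0|\ge n)\le Cn^{-1/2}\log n$.
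\item[(iii)] If $d<3\alpha$ and $d\le2$, then
\[
\Pb(|T_0|\ge n)\asymp n^{-(d-\alpha)/(d+\alpha)}.
\]
\end{itemize}
The upper bound in (iii) holds without the assumption $d\le2$.
\end{theorem}

\begin{theorem}\label{boxthm}
Let $\beta$ be critical, and suppose that $d<3\alpha$ and $d\le2$. Then for $r\ge1$,
\[
\sum_{x\in B_r}\Pb(0\con x)\asymp r^{\alpha},\qquad
\Eb\Big[\max_x|T_x\cap B_r|\Big]\asymp r^{(d+\alpha)/2}.
\]
Again, the upper bounds hold without the assumption $d\le2$.
\end{theorem}

The exponents in these statements will appear often, so we set
\begin{equation}\label{aD}
a:=\frac{d-\alpha}{d+\alpha},\qquad D:=\frac{d+\alpha}{2},\qquad\text{so that}\qquad 1+a=\frac dD,\quad 1-a=\frac\alpha D.
\end{equation}

\subsection{The magnetisation}\label{sec:mag}

Add to $\T_L$ a \emph{ghost} vertex $\dagger$, joined to every other vertex by an edge of weight $h>0$. Let $\theta^W_L(h)$ be the probability that $0\con\dagger$ in the arboreal gas on this enlarged graph. We omit the superscript $W$ when it is clear. The following regularity properties are proved in Section \ref{sec:limits}.

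\begin{lemma}\label{reglemma}
For every kernel $W$, the functions $\theta^W_L$ converge to a limit $\theta^W$, locally uniformly on $(0,\infty)$ and together with their first derivatives. The limit is increasing and concave, with values in $(0,1)$, and $\theta^W(h)$ is continuous in $W\in\ell^1$. The function $u(h):=\theta(h)/h$ is convex and strictly decreasing, as is $u_L(h):=\theta_L(h)/h$. Finally,
\begin{equation}\label{rate}
\theta_L(h)\le\theta(2h)+4\epsilon_L/h,\qquad\text{where }\epsilon_L:=\sum_xW(x)\min(1,d|x|/L).
\end{equation}
\end{lemma}

One should think of $\theta(1/n)$ as a substitute for $\Pb(|T_0|\ge n)$. Our main estimates for it are as follows.

\begin{theorem}\label{magthm}
Let $W=\beta J$ and $0<h\le1$.
\begin{itemize}
\item[(i)] If $\theta(0+)=0$, then $\theta(h)$ is at most $Ch^{1/2}$, $Ch^{1/2}\log(4/h)$ or $Ch^a$, according as $d>3\alpha$, $d=3\alpha$ or $d<3\alpha$.
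\item[(ii)] If $u(0+)=\infty$, then $\theta(h)\ge\frac12h^{1/2}$.
\item[(iii)] If $\theta(0+)=0$ and $u(0+)=\infty$, and if $d<3\alpha$ and $d\le2$, then $\theta(h)\ge ch^a$.
\end{itemize}
\end{theorem}

Here is the idea behind (i). Suppose that we add to $W$ a kernel $K$ which is spread very thinly. Each vertex acquires many weak new edges, and a proportion $\theta$ of them lead to the tree of $\dagger$. Their effect should be that of an extra field $\|K\|_1\theta$. In other words, $\theta^{W+tK}$ should nearly solve Burgers' equation $\partial_t\theta=\|K\|_1\,\theta\,\partial_h\theta$. This suggests a change of variables.

\begin{definition}
For $m>0$, let $\Theta^W(m)$ be the positive solution $\vartheta$ of $\vartheta=\theta^W(m\vartheta)$, or $0$ if there is none.
\end{definition}

The solution is unique, since the equation says that $u(m\vartheta)=1/m$. In these variables Burgers' equation becomes a translation of $m$. The key to the paper is that the error can be bounded with no information about $W$.

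\begin{prop}\label{compprop}
For all kernels $W$ and $K$, and all $m>0$,
\begin{equation}\label{comp}
\Big|\Theta^{W+K}(m)^2-\Theta^W\big(m+\|K\|_1\big)^2\Big|\le\frac{2\|K\|_\infty}{m\,(m+\|K\|_1)}.
\end{equation}
\end{prop}

Applying this on each dyadic scale, we can trade all edges longer than $r$ for a shift of order $r^{-\alpha}$ in $m$, at the cost of an error $r^{-(d-\alpha)/2}$ in $\Theta$. Mean-field critical behaviour corresponds to $\Theta(m)\asymp m$. At $m=r^{-\alpha}$, the error is negligible on this scale exactly when $d>3\alpha$. When $d<3\alpha$, it is the error which sets the size of $\Theta$. This gives $\Theta(m)\approx m^{(d-\alpha)/(2\alpha)}$, which is the same as $\theta(h)\approx h^a$.

\subsection{Discussion}

\subsubsection{Comparison with percolation}

The closest earlier results concern long-range Bernoulli percolation. There, continuity for $\alpha<d$ is due to Berger \cite{Berger}. Hutchcroft \cite{H1,H2,H3} found the critical cluster-size tail for $d>3\alpha$, for $d=3\alpha<6$, and for $d<3\alpha<3$, along with much finer information. The exponents in Theorems \ref{tailthm} and \ref{boxthm} agree with his, and the plan of adding edges in order of length comes from these papers.

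The two models are not expected to agree for all $\alpha$. For percolation in $d=2$, the exponents are predicted to stick at their nearest-neighbour values once $\alpha\ge43/24$ (see \cite{H2}). For forests, our formulae hold for every $\alpha\in(2/3,2)$, so no such crossover occurs in this range.

\subsubsection{Origins of the method}

Differential inequalities for a ghost field go back to Aizenman and Barsky \cite{AB}, and their link with Burgers' equation to Newman \cite{Newman}. The identities in Lemma \ref{idlemma} are combinatorial forms of those used in \cite{BCHS,BCH}. The expansion in cycles and dimers in Section \ref{sec:comb} is equivalent to the fermionic representation of \cite{CJSSS}. Bencs, Borb\'enyi and Csikv\'ari \cite{BBC} recently used a polymer expansion with negative activities to prove negative correlation for adjacent edges, and showed that the forest partition function is real-rooted in $h$; see also \cite{LL}. We make no claim to these ideas, but we prove the versions we need.

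Lemma \ref{threelemma} is a forest analogue of Gladkov's inequality for percolation \cite{Gladkov}, with constant $1$ in place of $8$. Lemma \ref{MWlemma} is a bound of Mermin--Wagner type \cite{MW}, and its proof resamples a spanning tree, as in \cite{HH}.

\subsubsection{Monotonicity, and other open questions}

We do not prove that there is only one critical value. Our theorems hold at each of them, with the same constants. Even monotonicity of the phases in $\beta$ is unknown; it would follow from the conjectured negative correlation of edges in weighted random forests (see \cite{GW,BCHS}).

When $3\le d<3\alpha$ we have no matching lower bound, since Section \ref{sec:low} needs $D<2$. The logarithms at $d=3\alpha$ are presumably not sharp. Nor do we obtain a scaling limit. For $d>3\alpha$ it is natural to expect the limit in Proposition \ref{MYprop} on the torus, with suitably periodised weights.

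\subsection{Plan of the paper}

Section \ref{sec:bounds} contains the proofs of Proposition \ref{compprop} and of Theorem \ref{magthm}(i) and (ii). In Section \ref{sec:sizes} we pass from the magnetisation to tree sizes, which gives Theorem \ref{phasethm} and reduces Theorem \ref{tailthm} to Theorem \ref{magthm}. In Section \ref{sec:low} we prove Theorems \ref{magthm}(iii) and \ref{boxthm}. Two combinatorial lemmas, used throughout, are proved in Section \ref{sec:comb}, and the limits $L\to\infty$ are justified in Section \ref{sec:limits}.

\section{Bounds on the magnetisation}\label{sec:bounds}

\subsection{Identities and correlation inequalities}

Let $V$ be any finite weighted graph. Given a field $h\in[0,\infty)^V$, join each $x$ to $\dagger$ with weight $h_x$, and let $\PP_h$ be the arboreal gas on $V\cup\{\dagger\}$. Each tree in $V$ receives at most one edge from $\dagger$, so the partition function is
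\[
Z(h)=\sum_{F}W^F\prod_{T}\Big(1+\sum_{x\in T}h_x\Big),
\]
where $F$ runs over forests on $V$, and $T$ over the trees of $F$.

Write $\partial_x=\partial/\partial h_x$, and $Z_S:=(\prod_{x\in S}\partial_x)Z$ for $S\subseteq V$. Then $Z_S$ is the total weight of the forests on $V\cup\{\dagger\}$ in which no two vertices of $S\cup\{\dagger\}$ are connected. In particular $Z_S\le Z$. On identifying these vertices, we see that $Z_S$ is also the partition function of $V\setminus S$ with field $h_y+\sum_{x\in S}W_{xy}$.

Paths are always self-avoiding, and may consist of a single vertex. For a path $\gamma$ in $V$, let $W^\gamma$ be the product of its edge weights, and let $Z_\gamma$ refer to its vertex set. Define
\begin{gather*}
\theta_x:=\PP_h(x\con\dagger),\qquad \chi_{xy}:=\partial_y\theta_x,\qquad \tau_{xy}:=\PP_0(x\con y),\\
q_{xy}:=\PP_h(x\con y,\ x\ncon\dagger),\qquad \rho_{xy}:=\PP_h(x\con\dagger,\ y\con\dagger).
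\end{gather*}

\begin{lemma}\label{idlemma}
We have $1-\theta_x=Z_x/Z$, and
\begin{gather}
q_{xy}=\sum_{\gamma:x\to y}W^\gamma\frac{Z_\gamma}{Z},\qquad \theta_x=\sum_yq_{xy}h_y,\label{paths}\\
\rho_{xy}-\theta_x\theta_y=q_{xy}-\chi_{xy},\label{cov}\\
\frac{\partial\log Z}{\partial W_{xy}}=\PP_h(x\ncon y)=1-\theta_x\theta_y-2q_{xy}+\chi_{xy}\qquad(x\ne y).\label{dW}
\end{gather}
\end{lemma}

\begin{proof}
The first claim is the description of $Z_x$ above. For the formula for $q_{xy}$, delete the edges of the path from $x$ to $y$. Next, $q_{xy}h_y$ is the probability that $x$ is joined to $\dagger$ by a path whose last edge is $y\dagger$, as we see by deleting this edge. Summing over $y$ gives $\theta_x$.

Differentiating $Z_x/Z$ gives $\chi_{xy}=(1-\theta_x)(1-\theta_y)-\partial_x\partial_yZ/Z$. Also $\PP_h(x\ncon\dagger,\,y\ncon\dagger)=q_{xy}+\partial_x\partial_yZ/Z$. So both sides of \eqref{cov} equal the covariance of the events $\{x\ncon\dagger\}$ and $\{y\ncon\dagger\}$.

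Finally, the edge $xy$ can be added to a forest exactly when $x\ncon y$. Since $\PP_h(x\con y)=q_{xy}+\rho_{xy}$, we obtain \eqref{dW} from \eqref{cov}.
\end{proof}

A function $\phi$ on $[0,\infty)^V$ is \emph{completely monotone} if $(-1)^k\partial_{x_1}\cdots\partial_{x_k}\phi\ge0$ for all $k\ge0$ and $x_1,\dots,x_k\in V$. The next two lemmas are proved in Section \ref{sec:comb}.

\begin{lemma}\label{CMlemma}
For every $S\subseteq V$, the ratio $Z_S/Z$ is completely monotone. Hence so are $1-\theta_x$, $q_{xy}$ and $\chi_{xy}$.
\end{lemma}

\begin{lemma}\label{threelemma}
For all $x,y,z\in V$, we have $\PP_0(x\con y\con z)^2\le\tau_{xy}\,\tau_{yz}\,\tau_{zx}$.
\end{lemma}

We record some consequences. First, $q_{xy}\le\tau_{xy}$. Secondly, Lemma \ref{CMlemma} for the graph $V\setminus(A\cap B)$ shows that $Z_B/Z_{A\cap B}$ is decreasing in $h$. Sending the field on $A\setminus B$ to infinity gives
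\begin{equation}\label{submod}
Z_{A\cup B}\,Z_{A\cap B}\le Z_AZ_B.
\end{equation}
Thirdly, Lemma \ref{threelemma} for the vertices $x,y,\dagger$ of the enlarged graph says that $\rho_{xy}^2\le\theta_x\theta_y(\rho_{xy}+q_{xy})$. Thus $\rho_{xy}(\rho_{xy}-\theta_x\theta_y)\le\theta_x\theta_yq_{xy}$, and so
\begin{equation}\label{covbound}
\rho_{xy}-\theta_x\theta_y\le\sqrt{\theta_x\theta_y\,q_{xy}}.
\end{equation}

On $\T_L$ with a constant field $h$, we write $q(x)=q_{0x}$ and so on, and use primes for derivatives in $h$. Then
\begin{equation}\label{sums}
\sum_xq(x)=u_L,\qquad\sum_x\chi(x)=\theta_L'.
\end{equation}
In particular $u_L\le\sum_\gamma W^\gamma$, summed over paths starting from $0$, and so
\begin{equation}\label{smallbeta}
u\le(1-\|W\|_1)^{-1}\qquad\text{if }\|W\|_1<1.
\end{equation}

\subsection{Proof of Proposition \ref{compprop}}

We start with some properties of $\Theta$, which hold equally for the function $\Theta_L$ defined from $\theta_L$. Let $H(v):=\inf\{h>0:u(h)\le v\}$, so that $m\Theta(m)=H(1/m)$. Then $\Theta$ is increasing and bounded by $1$, and hence $\Theta(m)\le\theta(m)$. Since $u$ is strictly decreasing, pointwise convergence of a sequence of such functions to $u$ implies convergence of their inverses, locally uniformly. So $\Theta_L\to\Theta$ locally uniformly, and $\Theta^W(m)$ is jointly continuous in $W\in\ell^1$ and $m>0$. Lastly, $H$ is convex because $u$ is. Therefore
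\begin{equation}\label{convex}
m^2\Theta(m)=mH(1/m)\quad\text{is a convex function of }m>0.
\end{equation}

It is now enough to prove \eqref{comp} on $\T_L$, with $K$ restricted to $B_L$. We drop the subscript $L$, and consider the weights $W+tK$ for $t\in[0,1]$. Since $N^{-1}(\log Z)'=1-\theta$, differentiating \eqref{dW} in $h$ gives
\begin{equation}\label{burgers}
\partial_t\theta=\|K\|_1\,\theta\theta'+\mathcal E,\qquad\text{where }\mathcal E:=\sum_xK(x)\big(q'(x)-\tfrac12\chi'(x)\big).
\end{equation}
By Lemma \ref{CMlemma}, every $q'(x)$ and every $\chi'(x)$ is non-positive. So \eqref{sums} gives
\[
\|K\|_\infty u'\le\mathcal E\le-\tfrac12\|K\|_\infty\theta''.
\]
The same lemma shows that $-\theta''$ is decreasing, whence
\[
-h^2u'(h)=\theta-h\theta'=-\int_0^hs\,\theta''(s)\,\mathrm ds\ge-\tfrac12h^2\theta''(h).
\]
We conclude that
\begin{equation}\label{errbound}
|\mathcal E|\le\|K\|_\infty|u'|.
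\end{equation}

Now set $m_t:=m+(1-t)\|K\|_1$ and $\vartheta_t:=\Theta^{W+tK}(m_t)$. Then $\vartheta_t$ is continuous in $t$. Since $u'<0$, it is smooth wherever it is positive, by the implicit function theorem. At such $t$, differentiate the relation $\vartheta_t=\theta^{W+tK}(m_t\vartheta_t)$, using \eqref{burgers}. The terms containing $\|K\|_1$ cancel, leaving
\[
(1-m_t\theta')\,\frac{\mathrm d\vartheta_t}{\mathrm dt}=\mathcal E,
\]
where everything is evaluated at $h=m_t\vartheta_t$. At this point
\[
1-m_t\theta'=\frac{\theta-h\theta'}{\theta}=m_t^2\,\vartheta_t\,|u'|.
\]
So the unknown factor $|u'|$ in \eqref{errbound} cancels too, and
\[
\Big|\frac{\mathrm d}{\mathrm dt}\vartheta_t^2\Big|\le\frac{2\|K\|_\infty}{m_t^2}\qquad\text{whenever }\vartheta_t>0.
\]
We integrate this over $[0,1]$ or, if $\vartheta_t$ vanishes somewhere, up to its first zero and from its last zero. Since $\int_0^1m_t^{-2}\,\mathrm dt=1/(m_0m_1)$, this proves \eqref{comp}.\qed

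\subsection{Proof of Theorem \ref{magthm}: the upper bounds}

Let $W=\beta J$. For $j\ge0$, let $W_j(x):=W(x)\mathbf 1_{\{|x|<2^j\}}$, and write $\Theta_j:=\Theta^{W_j}$ and $\mu_j:=\|W-W_j\|_1$. Then
\[
\mu_j\asymp\beta2^{-j\alpha},\qquad\|W_{j+1}-W_j\|_\infty\le C\beta2^{-j(d+\alpha)}.
\]
By Proposition \ref{compprop}, for every $m>0$,
\[
\big|\Theta_{j+1}(m+\mu_{j+1})^2-\Theta_j(m+\mu_j)^2\big|\le C\beta^{-1}2^{-j(d-\alpha)}.
\]
Also $\Theta_j(m+\mu_j)\to\Theta(m)$ as $j\to\infty$. Since $\alpha<d$, we may sum over scales to obtain
\begin{equation}\label{multiscale}
\big|\Theta(m)-\Theta_j(m+\mu_j)\big|\le\sigma_j:=C\beta^{-1/2}2^{-j(d-\alpha)/2}.
\end{equation}

Consider first $j=0$. We have $W_0=0$, for which the magnetisation is $h/(1+h)$, and so $\Theta_0(m)=(1-1/m)_+$. Letting $m\downarrow0$ in \eqref{multiscale} gives
\begin{equation}\label{largebeta}
\theta(0+)\ge1-(\beta\|J\|_1)^{-1}-C\beta^{-1/2},
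\end{equation}
which is positive for large $\beta$.

From now on suppose that $\theta(0+)=0$. By \eqref{smallbeta} we may assume that $\mu_0=\beta\|J\|_1\ge\frac12$. Put $b:=(d-\alpha)/(2\alpha)$.

\begin{lemma}\label{doubling}
For all $m>0$ and $\epsilon\in(0,1]$,
\[
\Theta(m)\le\tfrac12(1+\epsilon)\,\Theta(2m)+C(m/\epsilon)^b.
\]
\end{lemma}

\begin{proof}
If $8m/\epsilon>\mu_0$, the claim follows from $\Theta\le1$. Otherwise let $j$ be maximal with $\mu_j\ge8m/\epsilon$. Then $2^{-j\alpha}\le Cm/\epsilon$, and so $\sigma_j\le C(m/\epsilon)^b$.

By \eqref{convex}, the function $G(s):=(1+s/\mu_j)^2\,\Theta_j(s+\mu_j)$ is convex on $[0,\infty)$. Since $\Theta(0+)=0$, the bound \eqref{multiscale} gives $G(0)\le\sigma_j$. Also $(1+2m/\mu_j)^2\le1+\epsilon$. Using \eqref{multiscale} twice more,
\[
\Theta(m)-\sigma_j\le G(m)\le\tfrac12G(0)+\tfrac12G(2m)\le\tfrac12\sigma_j+\tfrac12(1+\epsilon)\big(\Theta(2m)+\sigma_j\big).\qedhere
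\]
\end{proof}

We iterate the lemma along $m=2^{-n}$. Let $A_n:=2^n\Theta(2^{-n})$, so that $A_0\le1$ and
\[
A_n\le(1+\epsilon)A_{n-1}+C\epsilon^{-b}2^{n(1-b)}.
\]
\begin{itemize}
\item If $d>3\alpha$, then $b>1$. Take $\epsilon=2^{-n(b-1)/(2b)}$. Both $\epsilon$ and the last term are summable in $n$, so $A_n\le C$.
\item If $d=3\alpha$, then $b=1$. Take $\epsilon=1/n$. Then $A_n/(n+1)\le A_{n-1}/n+C$, so $A_n\le C(n+1)^2$.
\item If $d<3\alpha$, then $b<1$. Fix $\epsilon$ with $1+\epsilon<2^{1-b}$. Then $A_n\le C2^{n(1-b)}$.
\end{itemize}
As $\Theta$ is increasing, for $m\le2$ it is bounded in the three cases by $Cm$, $Cm\log^2(4/m)$ and $Cm^b$.

Given $h\le1$, take $m=h/\theta(h)$, so that $\Theta(m)=\theta(h)$. Keeping only $x=0$ in \eqref{sums} shows that $u\ge1-\theta$, and hence $h\le m\le1+h\le2$. Substituting this $m$ and solving for $\theta(h)$ proves Theorem \ref{magthm}(i), since $b/(1+b)=a$.

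\subsection{Proof of Theorem \ref{magthm}: the mean-field lower bound}

This part applies to any kernel. Work on $\T_L$, and write $q(\gamma):=W^\gamma Z_\gamma/Z$, so that $u$ is the sum of $q(\gamma)$ over paths from $0$. We have
\[
-\frac{q'(\gamma)}{q(\gamma)}=\sum_z\big(\partial_z\log Z-\partial_z\log Z_\gamma\big).
\]
The summand is the amount by which $1-\theta_z$ drops when the field is sent to infinity at every vertex of $\gamma$. Do this one vertex at a time. Since $\partial_x\partial_y(1-\theta_z)\ge0$, the drop due to $x$ is largest when $x$ comes first, and in that case it equals $\partial_z\log Z-\partial_z\log Z_x=\chi_{xz}/(1-\theta)$. Writing $|\gamma|$ for the number of vertices of $\gamma$, we obtain
\[
-u'\le\frac{\theta'}{1-\theta}\sum_\gamma|\gamma|\,q(\gamma).
\]
If $\gamma$ is cut at one of its vertices into paths $\gamma_1$ and $\gamma_2$, then \eqref{submod} gives $q(\gamma)\le q(\gamma_1)q(\gamma_2)/(1-\theta)$. So the last sum is at most $u^2/(1-\theta)$, and $-u'/u^2\le\theta'/(1-\theta)^2$. That is,
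\[
\frac1{u(h)}-\frac1{1-\theta(h)}\quad\text{is non-increasing in }h.
\]
This property survives the limit $L\to\infty$. If $u(0+)=\infty$, the displayed function is therefore at most $-1$, which rearranges to $\theta^2\ge h(1-\theta)$. Theorem \ref{magthm}(ii) follows.

\section{Magnetisation and tree sizes}\label{sec:sizes}

In percolation, the ghost field does not change the law of the clusters. Here it does, so some care is needed to return to $h=0$.

\subsection{Removing the field}

\begin{lemma}\label{steiner}
On any finite weighted graph, for any field $h$,
\[
\EE_0\Big[\mathbf 1_{\{x\con y\}}\prod_{z\in T_x}(1+h_z)^{-1}\Big]\le q_{xy}(h).
\]
\end{lemma}

\begin{proof}
Attach to each $z\in V$ its own new leaf, by an edge of weight $h_z$, and let $V'$ be the set of these leaves. In the arboreal gas on $V\cup V'$, the restriction to $V$ has law $\PP_0$, and the new edges are present independently, with probabilities $h_z/(1+h_z)$. So the left-hand side is the probability of the event $E$ that $x$ and $y$ lie in a common tree which avoids $V'$.

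Condition on the union of all paths in the forest which join two vertices of $V'$, and let $S$ be the set of its vertices in $V$. The remaining edges may form any forest in which no two vertices of $S\cup V'$ are connected, with probability proportional to its weight. On $E$, the tree of $x$ avoids $S$. Identifying $V'$ with $\dagger$, we find that the conditional probability of $E$ is
\[
\sum_{\gamma:x\to y,\ \gamma\cap S=\emptyset}W^\gamma\frac{Z_{S\cup\gamma}(h)}{Z_S(h)}.
\]
By \eqref{submod} and \eqref{paths}, this is at most $q_{xy}(h)$.
\end{proof}

The following routine lemma is proved in Section \ref{sec:limits}.

\begin{lemma}\label{treelimit}
Along the subsequence defining $\Pb$, we have $\PP_0(|T_0|=n)\to\Pb(|T_0|=n)$ for each finite $n$. If $T_0$ is $\Pb$-a.s.\ finite, then the law of the partition into trees of any fixed finite set also converges.
\end{lemma}

\begin{prop}\label{transfer}
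For $W=\beta J$ and $h>0$,
\begin{equation}\label{lowertransfer}
\theta(h)\le\Eb\big[\min(2,h|T_0|)\big].
\end{equation}
If $\theta(0+)=0$, then also
\begin{equation}\label{uppertransfer}
\Eb\big[1-(1+h)^{-|T_0|}\big]\le\int_0^{2h}\frac{\theta(s)}s\,\mathrm ds.
\end{equation}
\end{prop}

\begin{proof}
On $\T_L$, Jensen's inequality gives
\[
\int_0^h(1-\theta_L(s))\,\mathrm ds=\frac1N\log\EE_0\prod_T(1+h|T|)\ge\EE_0\Big[\frac{\log(1+h|T_0|)}{|T_0|}\Big].
\]
Now $\int_0^h\theta_L\ge\frac12h\theta_L(h)$ by concavity, and $1-t^{-1}\log(1+t)\le\min(1,t/2)$. This proves \eqref{lowertransfer} on $\T_L$, and Lemma \ref{treelimit} lets us pass to the limit.

For \eqref{uppertransfer}, sum Lemma \ref{steiner} over $y$ to get $\EE_0[|T_0|(1+s)^{-|T_0|}]\le\theta_L(s)/s$. Integrating,
\[
\EE_0\big[1-(1+h)^{-|T_0|}\big]\le\int_0^h\frac{\theta_L(s)}s\,\mathrm ds.
\]
Fix $\delta>0$ such that $\epsilon_L\le L^{-2\delta}$ for large $L$, and split the integral at $N^{-2}$ and $L^{-\delta}$. The first piece is at most $1/N$, since $u_L\le N$. By \eqref{rate}, the second is at most $2\log N\,\big(\theta(2L^{-\delta})+4L^{-\delta}\big)$, which tends to zero by Theorem \ref{magthm}(i). By \eqref{rate} again, the third is at most $\int_0^hs^{-1}\theta(2s)\,\mathrm ds+4L^{-\delta}$. Letting $L\to\infty$ completes the proof.
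\end{proof}

\subsection{Proof of Theorem \ref{phasethm}}

Let $h\downarrow0$ in Proposition \ref{transfer}. From \eqref{lowertransfer} we get $\theta(0+)\le2\Pb(|T_0|=\infty)$ and $u(0+)\le\Eb|T_0|$. If $\theta(0+)=0$, then \eqref{uppertransfer} and Theorem \ref{magthm}(i) show that $T_0$ is a.s.\ finite, and Fatou's lemma gives $\Eb|T_0|\le2u(0+)$. So
\begin{equation}\label{char}
\beta\text{ is supercritical}\iff\theta(0+)>0,\qquad\beta\text{ is subcritical}\iff u(0+)<\infty.
\end{equation}
These conditions do not involve the subsequence.

Thus $\beta$ fails to be supercritical exactly when the bound in Theorem \ref{magthm}(i) holds for all $h\le1$, and fails to be subcritical exactly when the bound in (ii) does. The constants in these bounds do not depend on $\beta$, and $\theta(h)$ is continuous in $\beta$, so both conditions are closed. Small $\beta$ are subcritical by \eqref{smallbeta}, and large $\beta$ are supercritical by \eqref{largebeta}. Finally, $\beta_c$ lies on the boundary of one of these two disjoint open sets, so it belongs to neither.\qed

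\subsection{Proof of Theorem \ref{tailthm}}

Let $\beta$ be critical, so that $\theta(0+)=0$ and $u(0+)=\infty$. Taking $h=1/n$ in \eqref{uppertransfer} gives
\[
\Pb(|T_0|\ge n)\le2\int_0^{2/n}\frac{\theta(s)}s\,\mathrm ds,
\]
and all the upper bounds follow from Theorem \ref{magthm}(i).

For the lower bounds, \eqref{lowertransfer} gives
\[
2\Pb(|T_0|\ge n)\ge\theta(h)-h\,\Eb\big[|T_0|\wedge n\big].
\]
Let $\nu=1/2$ in case (i), and $\nu=a$ in case (iii). Then $\Eb[|T_0|\wedge n]\le Cn^{1-\nu}$ by the upper bound, while $\theta(h)\ge ch^\nu$ by Theorem \ref{magthm}(ii) or (iii). We take $h=\epsilon/n$ for a small constant $\epsilon$. In case (ii) we have $\Eb[|T_0|\wedge n]\le Cn^{1/2}\log n$, and we take $h=\epsilon/(n\log^2n)$.

This proves Theorem \ref{tailthm}, except that the lower bound in case (iii) relies on Theorem \ref{magthm}(iii), to which we now turn.

\section{Below the upper critical dimension}\label{sec:low}

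In this section $d<3\alpha$ and $\beta$ is critical, so that $\beta\le C$ by \eqref{largebeta}. All limits in $L$ are taken along the subsequence defining $\Pb$. We write
\[
\tau(x):=\Pb(0\con x),\qquad S_r:=\sum_{x,y\in B_r}\tau(x-y)=\Eb\sum_T|T\cap B_r|^2.
\]

\subsection{An upper bound on the two-point function}

\begin{lemma}\label{Slemma}
For $r\ge1$, we have $S_r\le Cr^{d+\alpha}$ and $\sum_{x\in B_r}\tau(x)\le Cr^\alpha$.
\end{lemma}

\begin{proof}
Work first on $\T_L$, with $B=B_r$ and $S=\sum_{x,y\in B}\tau_{xy}$. Let $M$ be the symmetric matrix $(\tau_{xy}^{1/2})_{x,y\in B}$. By Lemma \ref{threelemma},
\begin{equation}\label{third}
\EE_0\sum_T|T\cap B|^3\le\operatorname{tr}M^3\le(\operatorname{tr}M^2)^{3/2}=S^{3/2}.
\end{equation}
Removing the field outside $B$ can only decrease each $\theta_x$. So \eqref{paths} and Lemma \ref{steiner} give
\[
|B|\,\theta_L(h)\ge h\sum_{x,y\in B}q_{xy}(h\mathbf 1_B)\ge h\,\EE_0\sum_T|T\cap B|^2\big(1-h|T\cap B|\big)\ge hS-h^2S^{3/2}.
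\]
Let $L\to\infty$, using Lemma \ref{treelimit}, and take $h=\frac12S_r^{-1/2}$. By Theorem \ref{magthm}(i),
\[
S_r^{1/2}\le4|B_r|\,\theta(h)\le Cr^dS_r^{-a/2}.
\]
By \eqref{aD}, this is the first claim. The second follows, as $|B_r|\sum_{x\in B_r}\tau(x)\le S_{2r}$.
\end{proof}

\subsection{The correlation length}

We next show that in a field $h$, most of the mass of $q$ lies within distance $O(h^{-1/D})$ of the origin.

\begin{lemma}\label{MWlemma}
On $\T_L$, for any kernel $W$, any constant field $h>0$, and $1\le R\le L$,
\[
\sum_{|x|\ge R}q(x)\le\frac C{h^2}\sum_xW(x)\rho(x)\min\Big(1,\frac{|x|^2}{R^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $A\subseteq\T_L$ be the set of vertices connected to $\dagger$. Let $\Delta_A$ be the (positive semidefinite) weighted Laplacian of the graph induced on $A$, and let $G^A:=(h+\Delta_A)^{-1}$, extended by zero outside $A$.

Given $A$, the tree containing $\dagger$ is a weighted random spanning tree of $A\cup\{\dagger\}$. In such a tree, the path from $x$ to $\dagger$ is distributed as the loop-erasure of the weighted random walk from $x$ stopped at $\dagger$ \cite{Wilson}. So its last edge is $y\dagger$ with probability $hG^A_{xy}$. Comparing with the proof of \eqref{paths}, we see that $q_{xy}=\EE_h[G^A_{xy}]$.

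Let $\phi(x)=e^{\mathrm ik\cdot x}$ be a character of $\T_L$, restricted to $A$. By Cauchy--Schwarz,
\[
|A|\le\langle\phi,G^A\phi\rangle^{1/2}\,\langle\phi,(h+\Delta_A)\phi\rangle^{1/2}.
\]
Take expectations, and apply Cauchy--Schwarz again. With $Q:=\sum_xW(x)\rho(x)(1-\cos k\cdot x)$, the result is
\[
\sum_xq(x)\cos k\cdot x\ge\frac{\theta_L^2}{h\theta_L+Q}\ge u_L-\frac Q{h^2}.
\]
That is,
\begin{equation}\label{bogo}
\sum_xq(x)(1-\cos k\cdot x)\le\frac1{h^2}\sum_xW(x)\rho(x)(1-\cos k\cdot x).
\end{equation}

Now let $\psi(x):=(1-2|x|/R)_+$, and average \eqref{bogo} over $k$ with weights proportional to $|\hat\psi(k)|^2$. This replaces $1-\cos k\cdot x$ by $\|\psi-\psi(\cdot+x)\|_2^2/(2\|\psi\|_2^2)$. The latter equals $1$ for $|x|\ge R$. It is at most $C\min(1,|x|^2/R^2)$ for all $x$, since $\psi$ is $(2/R)$-Lipschitz and $\|\psi\|_2^2\ge cR^d$.
\end{proof}

For the rest of this section assume that $d\le2$. Then $\alpha<D<2$.

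\begin{lemma}\label{lengthlemma}
Let $h\le1$, $\ell\ge1$ and $R=\ell h^{-1/D}$. Then
\[
\limsup_{L\to\infty}\sum_{|x|\ge R}q(x)\le C\ell^{-\alpha}u(h).
\]
\end{lemma}

\begin{proof}
By \eqref{covbound}, we have $\rho(x)\le\theta_L^2+\theta_L\tau_{0x}^{1/2}$. So by Lemma \ref{MWlemma} and dominated convergence, the left-hand side is at most
\[
\frac C{h^2}\sum_{x\ne0}|x|^{-d-\alpha}\big(\theta^2+\theta\,\tau(x)^{1/2}\big)\min\Big(1,\frac{|x|^2}{R^2}\Big).
\]
By Lemma \ref{Slemma} and Cauchy--Schwarz, the sum of $\tau(x)^{1/2}$ over $2^j\le|x|<2^{j+1}$ is at most $C2^{jD}$. So the display is bounded by
\[
\frac C{h^2}\sum_{j\ge0}\big(\theta^22^{-j\alpha}+\theta2^{-jD}\big)\min\Big(1,\frac{4^j}{R^2}\Big)\le Cu\,\big(uR^{-\alpha}+h^{-1}R^{-D}\big),
\]
where we used $\alpha<D<2$. Finally, $u\le Ch^{a-1}=Ch^{-\alpha/D}$ by Theorem \ref{magthm}(i). So the last bracket is at most $C\ell^{-\alpha}+\ell^{-D}$.
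\end{proof}

\subsection{Proof of Theorem \ref{magthm}: the matching lower bound}

Let $\kappa(h):=h^{-a}\theta(h)$. We will show that if $\kappa$ is ever small, then $\theta$ is so close to linear that $u(0+)$ is finite.

On $\T_L$, we have $u_L-\theta_L'=\sum_x(q(x)-\chi(x))$. For $|x|<R$, the summand is at most $\theta_Lq(x)^{1/2}$, by \eqref{cov} and \eqref{covbound}. For $|x|\ge R$ we bound it by $q(x)$. Hence
\[
u_L-\theta_L'\le C\theta_L(R^du_L)^{1/2}+\sum_{|x|\ge R}q(x).
\]
Take $R=\ell h^{-1/D}$, for which $h\theta R^d=\kappa\ell^d$ by \eqref{aD}. Letting $L\to\infty$ and dividing by $u$, Lemma \ref{lengthlemma} gives
\[
-\frac{hu'}u=1-\frac{\theta'}u\le C(\kappa\ell^d)^{1/2}+C\ell^{-\alpha}.
\]
When $h\le1$ and $\kappa(h)\le1$, we may choose $\ell=\kappa^{-1/(d+2\alpha)}$, to obtain
\begin{equation}\label{ode}
-\frac{hu'}u\le C\kappa^{\alpha/(d+2\alpha)}.
\end{equation}

Fix $\kappa_0\in(0,1]$ so that the right-hand side of \eqref{ode} is at most $(1-a)/2$ when $\kappa\le\kappa_0$. Since $\kappa=h^{1-a}u$, we then have $h\kappa'/\kappa\ge(1-a)/2$ whenever $\kappa\le\kappa_0$.

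Suppose that $\kappa(h_0)\le\kappa_0$ for some $h_0\le1$. Then $\kappa$ stays below $\kappa_0$ as $h$ decreases from $h_0$, and indeed $\kappa(h)\le(h/h_0)^{(1-a)/2}$ on $(0,h_0]$. By \eqref{ode}, $-u'/u$ is integrable at $0$, so $u(0+)<\infty$. This contradicts \eqref{char}. Therefore $\kappa>\kappa_0$ on $(0,1]$, and the proofs of Theorems \ref{magthm} and \ref{tailthm} are complete.\qed

\subsection{Proof of Theorem \ref{boxthm}}

Both upper bounds follow from Lemma \ref{Slemma}, which did not use $d\le2$, since $\Eb[\max_x|T_x\cap B_r|^2]\le S_r$.

In Lemma \ref{lengthlemma}, fix $\ell$ so large that the right-hand side is at most $u/2$. Since $q(x)\le\tau_{0x}$, for $R=\ell h^{-1/D}$ we obtain
\[
\sum_{x\in B_R}\tau(x)\ge\tfrac12u(h)\ge ch^{-\alpha/D}\ge cR^\alpha.
\]
This covers all $R\ge\ell$, and for smaller $R$ the term $x=0$ suffices. It follows also that $S_r\ge cr^{d+\alpha}$.

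Now let $n=\epsilon r^D$, and let $X$ be the number of trees $T$ with $|T\cap B_r|\ge n$. By Theorem \ref{tailthm}, the other trees contribute at most
\[
|B_r|\,\Eb\big[|T_0|\wedge n\big]\le C\epsilon^{1-a}r^{d+\alpha}
\]
to $S_r$. Fix $\epsilon$ so that this is at most $S_r/2$. Then H\"older's inequality and the limit of \eqref{third} give $S_r/2\le(\Eb X)^{1/3}S_r$, and so $\Eb X\ge1/8$.

For the second moment, we sum over pairs of disjoint paths $\gamma:x\to y$ and $\gamma':z\to w$ in $\T_L$. By \eqref{submod},
\[
\PP_0(x\con y,\ z\con w,\ x\ncon z)=\sum_{\gamma,\gamma'}W^\gamma W^{\gamma'}\frac{Z_{\gamma\cup\gamma'}}Z\le\tau_{xy}\tau_{zw}.
\]
Passing to the limit and summing over $B_r^4$ gives $\Eb[X(X-1)]\le n^{-4}S_r^2\le C$. So $\Pb(X\ge1)\ge c$, which gives the remaining lower bound.\qed

\section{Proofs of the combinatorial lemmas}\label{sec:comb}

Both lemmas rest on one recursion. Let $w_x:=1+h_x+\sum_yW_{xy}$. We claim that
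\begin{equation}\label{rec}
Z=w_xZ_x-\sum_{y\ne x}W_{xy}\Big(Z_{\{x,y\}}+\sum_{\gamma:x\to y}W^\gamma Z_\gamma\Big).
\end{equation}
Indeed, the forests with $x\ncon\dagger$ have total weight $Z_x$, and those containing the edge $x\dagger$ have total weight $h_xZ_x$. In any other forest, the path from $x$ to $\dagger$ starts with an edge $xy$, where $y\in V$. Deleting this edge leaves an arbitrary forest with $x\ncon\dagger$ and $y\con\dagger$. The weight of such forests is $Z_x$, minus $Z_{\{x,y\}}$ for those where $y$ is joined to neither $x$ nor $\dagger$, minus $\sum_\gamma W^\gamma Z_\gamma$ for those where $y\con x$. This proves \eqref{rec}.

Note that passing from $Z$ to $Z_S$, viewed as a partition function on $V\setminus S$, does not change $w_x$ for $x\notin S$.

\subsection{Proof of Lemma \ref{CMlemma}}

Sums and products of completely monotone functions are completely monotone. We use induction on $|V|$; the case $S=\emptyset$ is trivial. If $x\in S$, then $Z_S/Z_x$ is a ratio of the same type on $V\setminus\{x\}$, with a shifted field, so it is completely monotone. It therefore suffices to treat $\phi:=Z_x/Z$.

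By \eqref{rec} and the previous remark, $\phi=1/(w_x-R)$, where $R$ is completely monotone. Hence
\[
-\partial_y\phi=\phi^2\,\big(\mathbf 1_{\{y=x\}}-\partial_yR\big).
\]
The bracket is completely monotone. So if the derivatives of $\phi$ up to order $k$ have the required signs, then so do those of order $k+1$. Since $\phi>0$, this completes the induction. The last assertion of the lemma follows from Lemma \ref{idlemma}.\qed

\subsection{Proof of Lemma \ref{threelemma}}

Regard $W$ as a symmetric matrix with zero diagonal. We first observe that
\begin{equation}\label{det}
Z=\prod_{\{x,y\}}\big(1-W_{xy}\partial_x\partial_y\big)\,\det\big(\operatorname{diag}(w)-W\big).
\end{equation}
To see this, expand the right-hand side. It is a sum over partitions of $V$ into single vertices $x$ with weight $w_x$, pairs $\{x,y\}$ with weight $-W_{xy}$, and oriented cycles of length at least two, each weighted by minus the product of $W$ along it. Sorting by the part containing $x$ gives the recursion \eqref{rec}, so \eqref{det} follows by induction on $|V|$.

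Call a polynomial in $h$ \emph{stable} if it has no zero with $\operatorname{Im}h_x>0$ for all $x$. The determinant in \eqref{det} is stable, because $W$ is real and symmetric. It is classical that each factor $1-W_{xy}\partial_x\partial_y$ preserves stability \cite{HL,LS}, and we recall why.

Let $P$ be stable and affine in each variable, with coefficient $1$ for $\prod_xh_x$. Then $\partial_xP=\lim_{h_x\to\mathrm i\infty}P/h_x$ is stable, by Hurwitz's theorem. Moreover $P/\partial_xP=h_x+\zeta$, where $\zeta$ does not depend on $h_x$, and stability forces $\operatorname{Im}\zeta\ge0$. So $P/\partial_xP$ has positive imaginary part whenever all the variables do. The same then holds for $\partial_xP/\partial_y\partial_xP$, and hence for
\[
\frac{P-W_{xy}\partial_x\partial_yP}{\partial_xP}=\frac P{\partial_xP}-W_{xy}\frac{\partial_y\partial_xP}{\partial_xP}.
\]
Thus $Z$ is stable.

Now let $x\neq y$, and fix real values of all variables except $h_y$, with $Z_{\{x,y\}}\ne0$. Then $Z/Z_x$ is a real fractional linear function of $h_y$, which maps the upper half-plane into its closure. So its determinant is non-negative. By continuity we obtain the Rayleigh inequality (compare \cite{Branden})
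\begin{equation}\label{rayleigh}
Z_xZ_y-Z\,Z_{\{x,y\}}\ge0\qquad\text{for all }h\in\mathbb R^V.
\end{equation}

We will use this for fields of both signs. The lemma is trivial unless $x,y,z$ are distinct. In that case, let $p:=\PP_0(x\con y\con z)$, and take $h=s\mathbf 1_{\{z\}}$ for real $s$. After division by $Z(0)$, we have
\begin{gather*}
Z=1+s,\qquad Z_x=1+s-s\tau_{xz},\qquad Z_y=1+s-s\tau_{yz},\\
Z_{\{x,y\}}=1-\tau_{xy}+s\,(1-\tau_{xy}-\tau_{xz}-\tau_{yz}+2p),
\end{gather*}
where the last bracket is the probability that $x,y,z$ lie in three different trees. So \eqref{rayleigh} reads
\[
\tau_{xy}(1+s)^2-2p\,s(1+s)+\tau_{xz}\tau_{yz}\,s^2\ge0.
\]
The ratio $(1+s)/s$ takes every real value except $1$. Hence this quadratic form in $(1+s,s)$ is positive semidefinite, and $p^2\le\tau_{xy}\tau_{xz}\tau_{yz}$.\qed

\section{From the torus to $\Z^d$}\label{sec:limits}

\subsection{Proof of Lemma \ref{reglemma}}

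Let $f_L(h):=N^{-1}\log Z(h)$ on $\T_L$. By \eqref{dW}, altering some weights changes $\log Z$ by at most the total size of the alteration.

Consider the box $B_L$ with weights $W(x-y)\mathbf 1_{\{|x-y|\le L\}}$, where differences are now taken in $\Z^d$. It is obtained from $\T_L$ by deleting edges of total weight at most $\epsilon_L$ per vertex. Likewise, as $M\to\infty$, deleting weight at most $\epsilon_L+o(1)$ per vertex turns $\T_M$ into disjoint copies of this box, together with $o(M^d)$ isolated vertices. So $\limsup_M|f_M(h)-f_L(h)|\le2\epsilon_L$. Since $\epsilon_L\to0$, the functions $f_L$ converge to a limit $f$, with
\begin{equation}\label{frate}
|f_L-f|\le2\epsilon_L.
\end{equation}

We have $f_L'=1-\theta_L$. By Lemma \ref{CMlemma}, $\theta_L$ is increasing and concave, and $\theta'_L$ is decreasing and convex, with $0\le\theta_L'(h)\le1/h$. So both families are equicontinuous on compact subsets of $(0,\infty)$, and the convergence of $f_L$ identifies their limits as $\theta:=1-f'$ and $\theta'$. Since $f$ is Lipschitz in $W\in\ell^1$, the same argument gives continuity of $\theta^W(h)$ in $W$.

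From $u_L\ge q(0)=1-\theta_L$ and from \eqref{rec}, we have
\[
\frac h{1+h}\le\theta_L(h)\le1-\frac1{1+h+\|W\|_1},
\]
so $\theta$ takes values in $(0,1)$. By \eqref{sums} and Lemma \ref{CMlemma}, $u_L$ is convex and non-increasing, and hence so is $u$. Both are positive and tend to zero at infinity, so they have strictly negative derivatives. Finally, by \eqref{frate},
\[
h\theta_L(h)\le\int_h^{2h}\theta_L(s)\,\mathrm ds\le\int_h^{2h}\theta(s)\,\mathrm ds+4\epsilon_L\le h\theta(2h)+4\epsilon_L,
\]
which is \eqref{rate}.\qed

\subsection{Proof of Lemma \ref{treelimit}}

A given path $\gamma$ lies in the forest with probability at most $W^\gamma$, both on $\T_L$ and under $\Pb$. So the probability that some edge longer than $R$ lies on a forest path of at most $n$ steps from $0$ is at most
\[
\sum_{k=1}^nk\,\|W\|_1^{k-1}\sum_{|x|>R}W(x).
\]
This tends to zero as $R\to\infty$, uniformly in $L$. Outside this event, and for $L>nR$, the edges inside $B_{nR}$ determine whether $|T_0|\le n$, and determine $T_0$ when this holds. The first claim now follows from weak convergence.

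If $T_0$ is $\Pb$-a.s.\ finite, the first claim shows that $|T_0|$ is tight along the subsequence. Applying the same approximation at each vertex of the given finite set proves the second claim.\qed

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and D.~J.~Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.

\bibitem{Aldous} D.~Aldous. Brownian excursions, critical random graphs and the multiplicative coalescent. \emph{Ann. Probab.} 25, 1997.

\bibitem{BCH} R.~Bauerschmidt, N.~Crawford and T.~Helmuth. Percolation transition for random forests in $d\ge3$. \emph{Invent. Math.} 237, 2024.

\bibitem{BCHS} R.~Bauerschmidt, N.~Crawford, T.~Helmuth and A.~Swan. Random spanning forests and hyperbolic symmetry. \emph{Comm. Math. Phys.} 381, 2021.

\bibitem{BBC} F.~Bencs, M.~Borb\'enyi and P.~Csikv\'ari. Random cluster model on locally tree-like graphs for all non-negative $q,w$. arXiv:2612.19358.

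\bibitem{Berger} N.~Berger. Transience, recurrence and critical behavior for long-range percolation. \emph{Comm. Math. Phys.} 226, 2002.

\bibitem{Branden} P.~Br\"and\'en. Polynomials with the half-plane property and matroid theory. \emph{Adv. Math.} 216, 2007.

\bibitem{CJSSS} S.~Caracciolo, J.~L.~Jacobsen, H.~Saleur, A.~D.~Sokal and A.~Sportiello. Fermionic field theory for trees and forests. \emph{Phys. Rev. Lett.} 93, 2004.

\bibitem{DGS} Y.~Deng, T.~M.~Garoni and A.~D.~Sokal. Ferromagnetic phase transition for the spanning-forest model ($q\to0$ limit of the Potts model) in three or more dimensions. \emph{Phys. Rev. Lett.} 98, 2007.

\bibitem{Gladkov} N.~Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.

\bibitem{GW} G.~R.~Grimmett and S.~N.~Winkler. Negative association in uniform forests and connected graphs. \emph{Random Structures Algorithms} 24, 2004.

\bibitem{HH} N.~Halberstam and T.~Hutchcroft. Uniqueness of the infinite tree in low-dimensional random forests. arXiv:2302.12224.

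\bibitem{HL} O.~J.~Heilmann and E.~H.~Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.} 25, 1972.

\bibitem{H1} T.~Hutchcroft. Critical long-range percolation I: High effective dimension. arXiv:2508.18807.

\bibitem{H2} T.~Hutchcroft. Critical long-range percolation II: Low effective dimension. arXiv:2508.18808.

\bibitem{H3} T.~Hutchcroft. Critical long-range percolation III: The upper critical dimension. arXiv:2508.18809.

\bibitem{LL} J.~Leake and A.~Li. Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model. arXiv:2611.05228.

\bibitem{LS} E.~H.~Lieb and A.~D.~Sokal. A general Lee--Yang theorem for one-component and multicomponent ferromagnets. \emph{Comm. Math. Phys.} 80, 1981.

\bibitem{LP} T.~{\L}uczak and B.~Pittel. Components of random forests. \emph{Combin. Probab. Comput.} 1, 1992.

\bibitem{MY} J.~B.~Martin and D.~Yeo. Critical random forests. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 15, 2018.

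\bibitem{MW} N.~D.~Mermin and H.~Wagner. Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models. \emph{Phys. Rev. Lett.} 17, 1966.

\bibitem{Newman} C.~M.~Newman. Percolation theory: a selective survey of rigorous results. In \emph{Advances in Multiphase Flow and Related Problems}, SIAM, 1986.

\bibitem{Wilson} D.~B.~Wilson. Generating random spanning trees more quickly than the cover time. In \emph{Proc. 28th ACM Symposium on Theory of Computing}, 1996.

\end{thebibliography}
\end{document}
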